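# The discrete spherical maximal theorem in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Magyar, Stein and Wainger bounded the discrete spherical maximal function on $\ell^p(\mathbb Z^d)$ for $d\ge5$. In dimension four, with squared radii divisible by 4 excluded, boundedness was not known for any finite $p$. We prove it for all $p>4+\sqrt2$. We deduce a pointwise ergodic theorem for spheres in $\mathbb Z^4$ and a pinned distance theorem for dense subsets of $\mathbb Z^4$.

## 1. Introduction

For $\lambda\in\mathbb N$ let
$$S_\lambda=\{u\in\mathbb Z^d:|u|^2=\lambda\},\qquad A_\lambda f(x)=\frac1{|S_\lambda|}\sum_{u\in S_\lambda}f(x+u).$$
Magyar, Stein and Wainger [MSW] proved that $\sup_\lambda|A_\lambda f|$ is bounded on $\ell^p(\mathbb Z^d)$ for $d\ge5$ and $p>d/(d-2)$. Lyall, Magyar, Newman and Woolfitt [LMNW] extended the $\ell^2$ bound to $k$-simplices when $d\ge2k+3$, which for spheres is again $d\ge 5$. Both arguments integrate the absolute value of a theta function. In dimension four this gives no saving on the minor arcs.

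From now on $d=4$. Since $|S_{4^j}|=24$ for $j\geq1$, some radii must be excluded. Call $\lambda$ *admissible* if $4\nmid\lambda$. Jacobi's formula then gives $|S_\lambda|=8\sum_{n\mid\lambda}n\ge8\lambda$. Put
$$A_*f=\sup_{\lambda\text{ admissible}}|A_\lambda f|.$$
A point mass shows that $A_*$ is unbounded on $\ell^p$ for $p\le2$. It is conjectured to be bounded for $p>2$; see Hughes [H1].

The previous results in dimension four treat sparse or lacunary radii [H1, AM], a single radius [HY], or $\ell^p\to\ell^q$ bounds with $q>p$ [H2]. To my knowledge no $\ell^p\to\ell^p$ bound with $p<\infty$ was known. In September 2026, Hormozi, Niksiński and Wróbel [HNW] described the question, for odd $\lambda$, as "one of the major open problems in this field".

**Theorem 1.** *$A_*$ is bounded on $\ell^p(\mathbb Z^4)$ for every $p>4+\sqrt2$.*

The remaining range $2<p\le4+\sqrt2$ of the conjecture is not settled here.

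The proof also extends two principal applications of the theory from $d\ge5$ to $d=4$: Magyar's ergodic theorem [M1] and the pinned distance theorem of Lyall and Magyar [LM]. For a measure-preserving $\mathbb Z^4$-action $(T^u)$ on a probability space, define $A_\lambda$ with $f(T^ux)$ in place of $f(x+u)$. Let $\mathcal K_q$ be the $\sigma$-algebra of $q\mathbb Z^4$-invariant sets, and let $\mathcal K=\bigvee_q\mathcal K_q$.

**Theorem 2.** *Let $f\in L^p$ with $p>4+\sqrt2$. If $\mathbb E(f\mid\mathcal K)=0$, then $A_\lambda f\to0$ almost everywhere as $\lambda\to\infty$ through admissible values. In particular, for a totally ergodic action, $A_\lambda f\to\int f$ almost everywhere for all $f\in L^p$.*

**Theorem 3.** *Let $E\subset\mathbb Z^4$ have upper Banach density $\delta>0$, and let $\eta>0$. There are $q,\lambda_0$ such that for every $\lambda_1$ some $x\in E$ satisfies*
$$|E\cap(x+qS_\lambda)|\ge(\delta-\eta)|S_\lambda|\quad\text{for all admissible }\lambda\in[\lambda_0,\lambda_1].$$

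**The method.** As in [LMNW], we decompose the function into major and minor arc parts. On the minor arcs each dyadic block of radii is essentially bounded on $\ell^2$, but without decay, so the blocks cannot be summed.

The new step is to slice a sphere of radius about $N$ into lattice circles. A typical point of the sphere lies on a circle containing a power of $\log N$ lattice points, related by conjugating Gaussian prime factors. We show that the values of a minor arc function at these points are nearly independent, to any fixed order. This gives square-root cancellation on almost all circles. A Kakeya-type inequality then shows that, for almost all centres, no sphere contains many exceptional circles.

Off a small set, the minor arc part is therefore at most about $(\log N)^{-\gamma}$, where
$$\gamma=1-2^{-1/2}.$$
At level $\alpha$ only about $\alpha^{-1/\gamma}$ scales remain, and $2+1/\gamma=4+\sqrt2$.

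The independence estimate adapts the degree-lowering method of Peluse and Prendiville [Pe, PP] and the concatenation argument of Kuca and Kravitz–Kuca–Leng [Ku, KKL]. We prove the versions we need.

## 2. Reduction to three propositions

Write $e(t)=e^{2\pi \mathrm it}$ and $\hat f(\xi)=\sum_x f(x)e(-x\cdot\xi)$. Let $\|\xi\|$ be the sup-norm distance from $\xi$ to the integer lattice. Throughout, $N$ is a large power of two, and
$$L=\log N,\qquad R=N^{0.99}.$$
Write $\lambda\sim N^2$ if $\lambda$ is admissible and $N^2/4<\lambda\le N^2$. Put $M_Nf=\sup_{\lambda\sim N^2}|A_\lambda f|$.

Fix a smooth even $\phi:\mathbb R^2\to[0,1]$, supported in $[-1,1]^2$ and equal to 1 on $[-\frac12,\frac12]^2$. Let $\phi_4=\phi\otimes\phi$.

### Quoted results

We use Stein's spherical maximal theorem on $L^2(\mathbb R^4)$ [St] and the following results.

**(A) Kloosterman refinement** ([M2, Lemma 1 and (1.13)]; see [H1, §2]). For $(a,s)=1$ and $l\in\mathbb Z^4$ put
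$$G(a,s,l)=s^{-4}\sum_{u\bmod s}e\Big(\frac{a|u|^2+l\cdot u}s\Big),\qquad K_\lambda(s,l)=\sum_{\substack{a\bmod s\\(a,s)=1}}e(-a\lambda/s)G(a,s,l).$$
Then $|G|\le4s^{-2}$. If $s=2^js_1$ with $s_1$ odd, then $|K_\lambda(s,l)|\ll s^{-3/2+o(1)}(s_1,\lambda)^{1/2}2^{j/2}$. Uniformly in $\xi$,
$$\sum_{u\in S_\lambda}e(u\cdot\xi)=\pi^2\lambda\sum_{s\le\sqrt\lambda}\sum_{l\in\mathbb Z^4}K_\lambda(s,l)\Psi(s\xi-l)\,\hat\sigma\big(\sqrt\lambda(\xi-l/s)\big)+O(\lambda^{3/4+o(1)}).$$
Here $\Psi$ is a fixed bump function, supported in $[-\frac14,\frac14]^4$ and equal to 1 near 0. The measure $\sigma$ is the uniform probability measure on the unit sphere, so $|\hat\sigma(\xi)|\ll(1+|\xi|)^{-3/2}$.

**(B) Sampling** [MSW, Corollary 2.1]. Suppose multipliers $m_j$ supported in $[-\frac1{2q},\frac1{2q}]^4$ satisfy a maximal inequality on $L^2(\mathbb R^4)$. Then the multipliers $\sum_{b\in\mathbb Z^4}m_j(\xi-b/q)$ satisfy it on $\ell^2(\mathbb Z^4)$, up to an absolute constant.

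**(C) Ionescu–Wainger theorem** [IW, Theorem 1.5]. Let $\rho>0$ and let $P$ be a large integer. There is a set of integers $\mathcal Q$ with $\{1,\dots,P\}\subset\mathcal Q\subset[1,e^{P^\rho}]$ and the following property. If $R\ge e^{P^{2\rho}}$, the multiplier
$$\sum_{b/q\in\mathbb Q^2\text{ reduced},\ q\in\mathcal Q}\phi(R(\xi-b/q))\tag{1}$$
has norm $O_{r,\rho}((\log P)^{O_\rho(1)})$ on $\ell^r(\mathbb Z^2)$ for each $1<r<\infty$.

**(D) Vinogradov's lemma** [GT, Lemma 3.2]. Let $0<\delta<1/2$, $H\ge10/\delta$ and $0<\eta<\delta/100$. Suppose $\|n\theta+\beta\|\le\eta$ for at least $\delta H$ integers $n$ in an interval of length $H$. Then $\|q\theta\|\ll\delta^{-O(1)}\eta/H$ for some $1\le q\ll\delta^{-O(1)}$.

### The decomposition

Let $B$ be a large constant, and apply (C) with $P=\lceil L^B\rceil$ and $\rho=1/(10B)$. All denominators in (1) are then $N^{o(1)}$. The multiplier (1) is even, takes values in $[0,1]$, and equals 1 on
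$$\mathfrak M=\{\xi\in\mathbb T^2:\ \|\xi-b/q\|\le1/(2R)\text{ for some }b\in\mathbb Z^2,\ q\le L^B\}.$$
Its norm on $\ell^\infty$ is $N^{o(1)}$, by the triangle inequality.

Write $x=(x',x'')\in\mathbb Z^2\times\mathbb Z^2$. Let $\Pi'$ and $\Pi''$ apply (1) in $x'$ and $x''$ respectively, and put $\Pi_N=\Pi'\Pi''$.

**Proposition 4.** *Let $N_0$ be large in terms of $B$, and let $Q\ge1$. Suppose $\hat f$ vanishes within distance $N_0^{-0.99}$ of every rational point with denominator less than $Q$. (For $Q=1$ this is no condition.) Then*
$$\Big\|\sup_{N\ge N_0}M_N\Pi_Nf\Big\|_2\ll(Q^{-1/4}+N_0^{-1/20})\|f\|_2.$$

**Proposition 5.** *If $B$ and then $N$ are large enough, $\|M_N(1-\Pi_N)f\|_2\ll(\log L)\|f\|_2$.*

**Proposition 6.** *Let $0<\varepsilon<1/10$, and let $B$ and then $N$ be large enough. For real $f\in\ell^2(\mathbb Z^4)$ with $|f|\le1$ there is a function $\mathcal R_N$ with*
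$$M_N(1-\Pi_N)f\le L^{-\gamma+2\varepsilon}+\mathcal R_N,\qquad\|\mathcal R_N\|_2^2\ll L^{-2}\|f\|_2^2.$$

Proposition 6 is the main new estimate.

*Proof of Theorem 1.* Let $f=1_E$ with $E$ finite, and let $0<\alpha<1$. We bound $|\{A_*f>\alpha\}|$. The finitely many scales $N<N_0$ contribute $O(\alpha^{-2}|E|)$. So do all the terms $M_N\Pi_Nf$ together, by Proposition 4.

For scales with $L^{-\gamma+2\varepsilon}\le\alpha/4$ use Proposition 6. Since $\sum_NL^{-2}$ converges over dyadic $N$, these scales contribute $O(\alpha^{-2}|E|)$. There are $O(\alpha^{-1/(\gamma-2\varepsilon)})$ other scales, and for each we use Proposition 5. Hence
$$|\{A_*1_E>\alpha\}|\ll_\varepsilon\alpha^{-2-1/(\gamma-2\varepsilon)}\log^2(2/\alpha)\,|E|.$$
So $A_*$ has restricted weak type $(p,p)$ for all $p>2+1/\gamma$. Marcinkiewicz interpolation finishes the proof. ∎

## 3. The two $\ell^2$ estimates

**Lemma 7.** *Let $\lambda\sim N^2$, let $b/q\in\mathbb Q^4$ be reduced with $q\le N^{1/100}$, and let $\eta\in[-1/R,1/R]^4$. Then*
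$$\mathbb E_{u\in S_\lambda}e\big(u\cdot(b/q+\eta)\big)=c_\lambda(b/q)\,\hat\sigma(\sqrt\lambda\,\eta)+O(N^{-1/10}),$$
*where $|c_\lambda|\le1$ and*
$$c_\lambda(b/q)=\kappa_{\lambda,q}\sum_{q\mid s\mid q^\infty}K_\lambda(s,sb/q),\qquad0<\kappa_{\lambda,q}\le\pi^2/8.\tag{2}$$
*If $(q,2\lambda)=1$, then $c_\lambda(b/q)$ is the mean of $e(u\cdot b/q)$ over the solutions of $|u|^2\equiv\lambda\pmod q$.*

*Proof.* In (A), at most one $l$ contributes for each $s$. The bound on $K_\lambda$ gives
$$\sum_{s>N^{1/4}}\max_l|K_\lambda(s,l)|\ll N^{-1/8+o(1)}.$$
If $s\le N^{1/4}$ and $l/s\ne b/q$, then $|b/q+\eta-l/s|\gg N^{-0.26}$, so the factor $\hat\sigma$ is $O(N^{-1})$. The approximation therefore holds with
$$c_\lambda(b/q)=\frac{\pi^2\lambda}{|S_\lambda|}\sum_{q\mid s}K_\lambda(s,sb/q).$$

Let $\mathfrak S_p=\sum_{j\ge0}K_\lambda(p^j,0)$. The evaluation of Gauss sums gives $\mathfrak S_p=(1-p^{-2})\sum_{p^j\mid\lambda}p^{-j}$ for odd $p$. It gives $\mathfrak S_2=1$ for odd $\lambda$, and $\mathfrak S_2=3/2$ for $\lambda\equiv2\pmod 4$. Thus $|S_\lambda|=\pi^2\lambda\prod_p\mathfrak S_p$ by Jacobi's formula. The Chinese remainder theorem now gives (2), with $\kappa_{\lambda,q}=\prod_{p\mid q}\mathfrak S_p^{-1}$.

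Finally, expand the congruence $|u|^2\equiv\lambda\pmod{q^j}$ in additive characters. This shows that (2) is the limit as $j\to\infty$ of the mean of $e(u\cdot b/q)$ over its solutions. So $|c_\lambda|\le1$, and Hensel's lemma gives the last assertion. ∎

*Proof of Proposition 4.* For $\lambda\sim N^2$ write $A_\lambda\Pi_N=C_\lambda+E_\lambda$. Here $C_\lambda$ has multiplier
$$\sum_{b/q}c_\lambda(b/q)\,\hat\sigma(\sqrt\lambda(\xi-b/q))\,\phi_4(R(\xi-b/q)),$$
summed over the $N^{o(1)}$ rational points of $\mathbb T^4$ occurring in $\Pi_N$.

By Lemma 7, the kernel of $E_\lambda$ is at most $N^{-1/10+o(1)}R^{-4}$ everywhere. For $|x|>2N$, the kernels of both $A_\lambda\Pi_N$ and $C_\lambda$ are at most $N^{o(1)}R^{-4}(|x|/R)^{-10}$. These bounds give a majorant, independent of $\lambda\sim N^2$, with $\ell^1$ norm $O(N^{-1/20})$. Summing over $N\geq N_0$ handles $E_\lambda$.

Now consider the part of $C_\lambda$ coming from points whose two halves have exact denominators $q'$ and $q''$. Such points have denominator $q=\operatorname{lcm}(q',q'')$. Let $f_{q',q''}$ be the Fourier restriction of $f$ to the cubes of radius $\min((10q)^{-3},N_0^{-0.99})$ about them. This radius is at least $1/R$ at every scale $N\ge N_0$ where the pair occurs.

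Insert (2), and apply the triangle inequality in $s$ and in the variable $a$ defining $K_\lambda$. For fixed $s$ and $a$, multiplication by $G(a,s,sb/q)$ on the cube about each $b/q$ does not depend on $\lambda$ and has $\ell^2$ norm at most $4s^{-2}$. What remains are the periodizations in (B) of the multipliers $\hat\sigma(\sqrt\lambda\xi)\phi_4(R\xi)$. Their maximal operator is bounded on $\ell^2$, by (B) and the Stein and Hardy–Littlewood theorems.

The maximal function of this part of $C_\lambda f$ therefore has norm
$$\ll\sum_{q\mid s\mid q^\infty}\frac{\varphi(s)}{s^2}\,\|f_{q',q''}\|_2=\frac{\|f_{q',q''}\|_2}q.$$
For $q\in[Q_1,2Q_1)$ all the cubes are disjoint, and each $q$ arises from $q^{o(1)}$ pairs. By Cauchy–Schwarz this range contributes $O(Q_1^{-1/4}\|f\|_2)$. The terms with $q<Q$ vanish, and summing over $Q_1=Q,2Q,4Q,\dots$ finishes the proof. ∎

*Proof of Proposition 5.* Let $g=(1-\Pi_N)f$, and let $T_\theta$ have multiplier
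$$\Theta(\theta,\xi)=\sum_{u\in\mathbb Z^4}e^{-2\pi|u|^2/N^2}e(\theta|u|^2+u\cdot\xi).$$
Orthogonality in $\theta$ gives $M_Ng\ll N^{-2}\int_0^1|T_\theta g|\,d\theta$.

Write $\theta=a/q+\beta$ with $(a,q)=1$, $q\le N$ and $|\beta|\le1/(qN)$. Put $z=N^{-2}-\mathrm i\beta$ and $h=q(1+N^2|\beta|)\le2N$. By Poisson summation,
$$|\Theta|=\Big|(2z)^{-2}\sum_lG(a,q,l)e^{-\pi|\xi-l/q|^2/(2z)}\Big|\ll N^4h^{-2}e^{-c\|q\xi\|^2N^2/h^2}.$$

For dyadic $H$ let $I_H$ be the set of $\theta$ with $H/2<h\le H$. Each $q\le H$ accounts for measure $O(H/N^2)$ in $I_H$. Cauchy–Schwarz and Plancherel give
$$\Big\|N^{-2}\int_{I_H}|T_\theta g|\,d\theta\Big\|_2^2\ll\int D_H|\hat g|^2,\qquad D_H(\xi)=\frac1H\sum_{q\le H}e^{-c\|q\xi\|^2N^2/H^2}.$$
For the $O(\log L)$ values $H>NL^{-4}$ we use $D_H\le1$.

Suppose $H\le NL^{-4}$ and $D_H(\xi)\ge2L^{-2}$. Then at least $L^{-2}H$ integers $q\le H$ satisfy $\|q\xi\|\le LH/N$. It follows that $\|q\xi\|\le L^{O(1)}/N$ for some $q\le L^{O(1)}$. This is immediate if $H<10L^2$, and otherwise follows from (D) in each coordinate. For large $B$ it places $\xi$ in $\mathfrak M\times\mathfrak M$, where $\hat g=0$. So each of the $O(L)$ remaining values of $H$ contributes $O(L^{-1}\|f\|_2)$. ∎

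## 4. Cancellation on circles

Fix $\varepsilon$ as in Proposition 6. Identify $\mathbb Z^2$ with $\mathbb Z[\mathrm i]$, and put $\square(Z)=\mathbb Z^2\cap[-Z,Z]^2$.

We first state the independence estimate. Fix $s\ge1$ and $m\ge2$. Let $a_1,\dots,a_m$ be distinct monomials of the form $z_1^*\cdots z_s^*$, where each $z_j^*$ is $z_j$ or $\bar z_j$. Let $W,Z_1,\dots,Z_s$ be integers with
$$Z_j\ge\exp(L^\varepsilon/2),\qquad Z:=Z_1\cdots Z_s\le\exp(L^{1-\varepsilon/2}),\qquad N\le WZ\le2^{s+1}N.\tag{3}$$
Let $w\in\square(W)$ and $z_j\in\square(Z_j)$ be independent and uniform. For a weight $|c(z)|\le1$ define
$$\Lambda_c(g_1,\dots,g_m)=\mathbb E_{z,w}\,c(z)\sum_{x\in\mathbb Z^2}\prod_{i=1}^mg_i\big(x+wa_i(z)\big).$$

**Proposition 8.** *For every $A>0$ there are $B$ and $r\ge2$ such that the following holds for large $N$. Suppose $g_1,\dots,g_m\in\ell^2(\mathbb Z^2)$, $|g_1|\le N$, and $\hat g_1=0$ on $\mathfrak M$. With $h=\max_i|g_i|$,*
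$$|\Lambda_c(g_1,\dots,g_m)|\ll L^{-A}\sum_x\big(h(x)^2+h(x)^r\big).$$

This is proved in Section 5. Here we deduce Proposition 6.

Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ with $\exp(L^\varepsilon)<p\le\exp(L^{1-\varepsilon})$. Let $\omega(n)$ count the primes of $\mathcal P$ dividing $n$. Let $r_2(n)$ be the number of $u\in\mathbb Z^2$ with $|u|^2=n$.

**Lemma 9.** *There are $B$ and $r\ge2$, depending on $\varepsilon$, with the following property. Let $g\in\ell^2(\mathbb Z^2)$ be real, with $|g|\le N$ and $\hat g=0$ on $\mathfrak M$. Then for $0\le n\le N^2$,*
$$\Big|\sum_{|u|^2=n}g(x+u)\Big|\le L^\varepsilon2^{-\omega(n)/2}r_2(n)+F(x,n),$$
*where $F\ge0$ and $\sum_{x,n}F(x,n)^2\ll L^{-5}N^2(\|g\|_2^2+\|g\|_r^r)$.*

*Proof.* **Irregular radii.** Call $n$ irregular if $n=0$, or $r_2(n)>L^{12}$, or $p^2\mid n$ for some $p\in\mathcal P$. For such $n$ let $F$ be the left side above. The third moment of the divisor function gives $\sum_{n\le N^2}r_2(n)^3\ll N^2L^7$. Hence these $n$ contribute at most
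$$\|g\|_2^2\sum_{n\text{ irregular}}r_2(n)^2\ll\|g\|_2^2\Big(1+N^2L^{-5}+N^2L^{24}\sum_{p\in\mathcal P}p^{-2}\Big)\ll L^{-5}N^2\|g\|_2^2.$$

**Blocks.** For each $p\in\mathcal P$ fix a factorization $p=\pi_p\bar\pi_p$. Let $\mathcal D$ be the set of squarefree products $d$ of primes in $\mathcal P$ with $2^{\omega(d)}\le L^{12}$. These satisfy $d\le\exp(L^{1-\varepsilon/2})$. Let $\mathcal Z(d)$ consist of the $2^{\omega(d)}$ products obtained by choosing $\pi_p$ or $\bar\pi_p$ for each $p\mid d$.

Suppose $n$ is regular and $r_2(n)>0$. Then the $\mathcal P$-part $d$ of $n$ lies in $\mathcal D$. By unique factorization, the circle $|u|^2=n$ is the disjoint union of the $2^{-\omega(d)}r_2(n)$ blocks $w\mathcal Z(d)$ with $|w|^2=n/d$. Put
$$X(x,w,d)=\sum_{\zeta\in\mathcal Z(d)}g(x+w\zeta).$$
Let $F(x,n)$ be the sum of $|X|$ over those blocks with $|X|>L^\varepsilon2^{\omega(d)/2}$. The pointwise inequality then holds.

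Choose an even $m$ with $\varepsilon(m-2)\ge30$. Let $W_d$ be the power of two in $[N/\sqrt d,2N/\sqrt d)$. There are at most $L^{12}$ blocks in a circle, so Cauchy–Schwarz gives
$$\sum_{x}\sum_{n\text{ regular}}F^2\le L^{24-\varepsilon(m-2)}\mathcal S,\qquad\mathcal S=\sum_{d\in\mathcal D}2^{-m\omega(d)/2}\sum_{w\in\square(W_d)}\sum_xX^m.$$
Positivity has allowed us to drop the coprimality condition on $w$. It suffices to show that $\mathcal S\ll LN^2(\|g\|_2^2+\|g\|_r^r)$.

**The moment.** Expand $X^m$ over tuples $(\zeta_1,\dots,\zeta_m)\in\mathcal Z(d)^m$. There are $O_m(2^{m\omega(d)/2})$ tuples in which no value occurs exactly once. By Hölder's inequality they contribute
$$\ll\sum_{d\in\mathcal D}N^2d^{-1}\|g\|_m^m\ll LN^2\|g\|_m^m.$$

For any other tuple, define the *type* of $p\mid d$ to be the set $\{i:\bar\pi_p\mid\zeta_i\}$. Suppose $s\le2^m$ types occur, and let $z_j$ be the product of the $\pi_p$ of the $j$th type. Each $\zeta_i$ is then a monomial $z_1^*\cdots z_s^*$, and two of the $\zeta_i$ agree exactly when their monomials agree. After relabelling,
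$$\prod_{i=1}^mg(x+w\zeta_i)=\prod_{i=1}^{m'}g^{n_i}\big(x+wa_i(z)\big),$$
with distinct monomials $a_i$, $m'\ge2$ and $n_1=1$. The set of types determines $m'$, the $a_i$ and the $n_i$. Together with $z$, it determines $d$ and the tuple.

Sort the terms according to the set of types, the value $W=W_d$, and the powers of two $Z_j$ with $Z_j/2<|z_j|\le Z_j$. There are $O(L^{2^m+1})$ classes, and each satisfies (3). In each class, take absolute values outside the sums over $x$ and $w$, and extend $z_j$ to all of $\square(Z_j)$. The class then contributes
$$\ll N^2\,|\Lambda_c(g,g^{n_2},\dots,g^{n_{m'}})|$$
for a suitable weight $c$. Proposition 8 with $A=2^m$ completes the proof, on replacing its $r$ by $mr$. ∎

**Lemma 10.** *Uniformly for $\lambda\sim N^2$, we have $\mathbb E_{u\in S_\lambda}2^{-\omega(|u''|^2)/2}\ll L^{-\gamma(1-2\varepsilon)}$.*

*Proof.* Let $\mathcal P'$ consist of the primes of $\mathcal P$ not dividing $\lambda$. For $p\in\mathcal P'$ the congruence $|u|^2\equiv\lambda\pmod p$ has $p^3-p$ solutions. Of these, $(2p-1)(p-1)$ have $|u''|^2\equiv0$, a proportion $\beta_p=2/p+O(p^{-2})$.

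Let $d=N^{o(1)}$ be a squarefree product of primes in $\mathcal P'$. Lemma 7 and Fourier expansion modulo $d$ give
$$\mathbb P_{u\in S_\lambda}\big(d\text{ divides }|u''|^2\big)=\prod_{p\mid d}\beta_p+O(N^{-1/20}).\tag{4}$$
Since $\lambda$ has $O(L)$ prime factors, Mertens' theorem in progressions gives $\sum_{\mathcal P'}\beta_p=(1-2\varepsilon)\log L+O(1)$.

Let $\mathrm e_j$ be the elementary symmetric polynomials. For $x_p\in[0,1]$ and even $J$, the Bonferroni inequalities state that
$$\prod_p(1-x_p)\le\sum_{j\le J}(-1)^j\mathrm e_j(x)\le\prod_p(1-x_p)+\mathrm e_{J+1}(x).$$
Take $J\asymp(\log L)^2$, so that products of $J$ primes from $\mathcal P$ are $N^{o(1)}$. Apply the first inequality with $x_p=\gamma$ if $p$ divides $|u''|^2$, and $x_p=0$ otherwise. Average using (4), and apply the second inequality with $x_p=\gamma\beta_p$. The mean in the lemma is at most
$$\prod_{p\in\mathcal P'}(1-\gamma\beta_p)+\frac{(\sum\beta_p)^{J+1}}{(J+1)!}+O(N^{-1/30})\ll L^{-\gamma(1-2\varepsilon)}.\qquad∎$$

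The next lemma is Córdoba's $L^2$ Kakeya argument.

**Lemma 11.** *For $F\ge0$ on $\mathbb Z^2\times\mathbb Z$,*
$$\sum_{x\in\mathbb Z^2}\sup_{\lambda\sim N^2}\Big(\sum_{|u|\le N}F(x+u,\lambda-|u|^2)\Big)^2\ll N^2L\,\|F\|_2^2.$$

*Proof.* Choose $\lambda(x)$ attaining the supremum, and let
$$\Gamma_x=\{(y,\lambda(x)-|y-x|^2):|y-x|\le N\}.$$
By Schur's test for the Gram matrix of the functions $1_{\Gamma_x}$, it suffices to show that $\sum_v|\Gamma_x\cap\Gamma_{x+v}|\ll N^2L$.

The term $v=0$ is $O(N^2)$, and terms with $|v|>2N$ vanish. Otherwise write $v=kv_0$ with $v_0$ primitive. The points $y$ in the intersection lie on a line perpendicular to $v_0$, so there are $O(N/|v_0|)$ of them. Finally,
$$\sum_{k\le2N}\ \sum_{0<|v_0|\le2N/k}\frac N{|v_0|}\ll N^2L.\qquad∎$$

*Proof of Proposition 6.* We have
$$(1-\Pi_N)f=(1-\Pi'')f+(1-\Pi')\Pi''f.$$
Let $g$ be the first summand. The second is treated in the same way, with $x'$ and $x''$ exchanged.

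Each slice $g(x',\cdot)$ satisfies the hypotheses of Lemma 9. Let $F(x',x'',n)$ be the resulting function, extended by zero to other $n$. By (C) and $|f|\le1$, we have $\|g\|_2^2+\|g\|_r^r\ll L\|f\|_2^2$. Hence $\|F\|_2^2\ll L^{-4}N^2\|f\|_2^2$.

Summing over the circles $|u''|^2=\lambda-|u'|^2$ gives
$$|A_\lambda g(x)|\le L^\varepsilon\,\mathbb E_{u\in S_\lambda}2^{-\omega(|u''|^2)/2}+N^{-2}\sum_{|u'|\le N}F(x'+u',x'',\lambda-|u'|^2).$$
By Lemma 10 the first term is at most $\frac12L^{-\gamma+2\varepsilon}$ for large $N$. Apply Lemma 11 for each $x''$. The supremum over $\lambda\sim N^2$ of the second term then has squared $\ell^2$ norm $O(L^{-3}\|f\|_2^2)$. ∎

## 5. Proof of the independence estimate

We keep the setting of Proposition 8 and use the following conventions.

- $X\gtrapprox Y$ and $Y\lessapprox X$ mean that $X\ge L^{-C}Y$ for a constant $C$. In an implication, the exponents in the conclusion depend only on those in the hypothesis and on $s,m$. We take $N$ large in terms of all constants.
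- A function on $\mathbb Z^2$ is *local* if it is bounded by 1 and supported in a square of side $O(N)$.
- A frequency $\xi\in\mathbb T^2$ is *major* if $\|q\xi\|\lessapprox1/N$ for some $1\le q\lessapprox1$.

We often use the fact that a bounded nonnegative random variable with mean $\gtrapprox1$ is itself $\gtrapprox1$ with probability $\gtrapprox1$.

**Lemma 12.** *If $\mathbb E_z\big|\mathbb E_we\big(\sum_i\xi_i\cdot wa_i(z)\big)\big|\gtrapprox1$, then every $\xi_i$ is major.*

*Proof.* The phase $\Phi(w,z_1,\dots,z_s)$ is $\mathbb Z$-linear in each argument. Fix $v_0,\dots,v_s\in\{1,\mathrm i\}$. Summing the geometric series in $w$ shows that $\|\Phi(v_0,z)\|\lessapprox1/W$ with probability $\gtrapprox1$.

Suppose that for some $q\lessapprox1$, with probability $\gtrapprox1$,
$$\|q\Phi(v_0,\dots,v_{j-1},z_j,\dots,z_s)\|\lessapprox(WZ_1\cdots Z_{j-1})^{-1}.$$
The expression is affine in the $v_j$-coordinate of $z_j$. Apply (D) in that coordinate, which (3) permits, and pigeonhole the new denominator. This gives the same statement with $j+1$ in place of $j$. After $s$ steps, $\|q\Phi(v_0,\dots,v_s)\|\lessapprox1/N$ for some $q\lessapprox1$. Taking a product of denominators, one $q$ works for all choices of the $v_j$.

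Since the monomials are distinct,
$$\sum_{v\in\{1,\mathrm i\}^s}a_i(v)\overline{a_l(v)}=2^s\,1_{i=l}.$$
Hence $2^s\xi_l\cdot v_0=\sum_v\Phi\big(v_0\overline{a_l(v)},v\big)$. Each $v_0\overline{a_l(v)}$ is $\pm1$ or $\pm\mathrm i$, so $\xi_l$ is major. ∎

### Control by a Gowers norm

Let $\mathcal C$ denote complex conjugation. Put $\Delta_hf(x)=f(x)\overline{f(x+h)}$, and iterate this for tuples $h$. Define
$$U_k(f)=N^{-2k-2}\sum_{x,h_1,\dots,h_k}\Delta_hf(x).$$

We use the *box inequality*, which follows from $k$ applications of Cauchy–Schwarz. Let $t_1,\dots,t_k$ be independent, and let $|b_j|\le1$ with $b_j$ not depending on $t_j$. Then
$$\Big|\mathbb E_t\,G(t)\prod_jb_j(t)\Big|^{2^k}\le\mathbb E_{t^0,t^1}\prod_{\nu\in\{0,1\}^k}\mathcal C^{|\nu|}G(t^\nu).$$
Here $t^0,t^1$ are independent copies of $t$, and $t^\nu=(t_j^{\nu_j})_j$.

Let $I(d)=d\mathbb Z^2\cap\square(N)$. Let $\mu_d$ be the law of the difference of two independent uniform elements of $I(d)$. For $k\ge1$ put
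$$[f]_{d_1,\dots,d_k}=N^{-2}\,\mathbb E_{h_j\sim\mu_{d_j}}\sum_x\Delta_hf(x)\ge0.$$
Write $d^{(k)}$ for the list of $k$ copies of $d$. For local $f$ and $b_j$ as above, the box and Hölder inequalities give
$$\Big|N^{-2}\sum_x\mathbb E_{t_j\in I(d_j)}f(x+t_1+\dots+t_k)\prod_jb_j(x,t)\Big|^{2^k}\ll[f]_{d_1,\dots,d_k}.\tag{5}$$

**Lemma 13.** *There is $K=K(m)\geq2$ with the following property. If all $|f_i|\le1$, the function $f_l$ is local, and $|\Lambda_c(f_1,\dots,f_m)|\gtrapprox N^2$, then $U_K(f_l)\gtrapprox1$.*

*Proof.* We use a standard sublevel bound. For a fixed nonzero integer polynomial $P$ in $n$ variables, the set $\{|P|\le\eta\}$ has measure $O(\eta^{\beta})$ for some $\beta>0$. This holds in a fixed real cube, and in $\mathbb Z_p^n$ with the $p$-adic absolute value, uniformly in $p$. It follows by factoring in one variable and applying induction to the leading coefficient.

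**Step 1: norms along sublattices.** Put $\alpha_i=a_i(z)-a_l(z)$ and $D=\prod_{i\ne l}|\alpha_i|^2$. If this product vanishes, set $D=1$. Then $D\le N^{1/10}$.

Each $|\alpha_i|^2/Z^2$, for $i\ne l$, is a fixed nonzero polynomial in the coordinates of the $z_j/Z_j$. These lie on a grid whose mesh is smaller than any power of $1/L$. So for any $C$, with probability at least $1-L^{-C}$, we have $|\alpha_i|\gtrapprox Z$ for all $i\ne l$.

Fix such a $z$. In the sum
$$\sum_{x,w}1_{\square(W)}(w)\,f_l(x)\prod_{i\ne l}f_i(x+\alpha_iw)$$
substitute
$$x\mapsto x+\sum_{i=1}^mt_i,\qquad w\mapsto w-\sum_{i\ne l}t_i/\alpha_i,$$
and average over $t_i\in I(D)$. This is valid because $\alpha_i$ divides $D$ in $\mathbb Z[\mathrm i]$. For $i\ne l$ the factor $f_i$ does not depend on $t_i$, and the cutoff does not depend on $t_l$. Only $\lessapprox W^2$ values of $w$ contribute. Applying (5) for each $w$, and then averaging in $z$, we get
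$$\mathbb E_D[f_l]_{D^{(m)}}\gtrapprox1.\tag{6}$$

**Step 2: near coprimality.** Let $D'$ be an independent copy of $D$. We claim that for every $C$ there is $C'$ with
$$\mathbb P\big(\gcd(D,D')>L^{C'}\big)\le L^{-C}.\tag{7}$$

Let $\varrho(q)$ be the density of zeros modulo $q$ of the polynomial defining $D$. It is multiplicative. The Schwartz–Zippel and sublevel bounds give $\varrho(p^j)\ll\min(p^{-1},p^{-\beta j})$, so $\varrho(p^j)^2\ll p^{-3/2-\beta j/2}$. Therefore $\sum_qq^{\beta/4}\varrho(q)^2<\infty$.

Put $Y=L^{C'}$. If the gcd exceeds $Y$, it has a divisor in $(Y,Y^2]$ or a prime factor larger than $Y$. For $q\le Y^2$ we have $\mathbb P(q\mid D)\ll\varrho(q)$, so the first event has probability $O(Y^{-\beta/4})$. For the second, fix $D'$, which has $O(L)$ prime factors. By Schwartz–Zippel, a given prime larger than $Y$ divides $D$ with probability $O(1/Y+1/\min_j Z_j)$. This proves (7).

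**Step 3: concatenation.** Put $K_1=2$ and $K_k=2K_{k-1}+1$. We show by induction on $k$ that, for all local $f$,
$$\mathbb E_D[f]_{D^{(k)}}\gtrapprox1\quad\Longrightarrow\quad U_{K_k}(f)\gtrapprox1.$$
Together with (6), this proves the lemma.

We can write
$$[f]_{D^{(k)}}=N^{-2}\sum_xf(x)\,\mathbb E_{h\sim\mu_D}\overline{f(x+h)}\,V_{D,h}(x),$$
where
$$V_{D,h}(x)=\mathbb E_{v\sim\mu_D^{k-1}}\prod_{\nu\in\{0,1\}^{k-1}\setminus\{0\}}\mathcal C^{|\nu|}\Delta_hf(x+\nu\cdot v).$$
Cauchy–Schwarz in $x$ gives
$$\mathbb E_{D,D',h,h'}\Big|N^{-2}\sum_x\Delta_{h-h'}f(x+h')\,V_{D,h}(x)\overline{V_{D',h'}(x)}\Big|\gtrapprox1.\tag{8}$$
By (7) we may restrict to $\gcd(D,D')\lessapprox1$. Since $DD'\le N$, the variable $h-h'$ then takes each value with probability $\ll\gcd(D,D')^2/N^2\lessapprox N^{-2}$.

If $k=1$, then $V=1$. So $N^{-4}\sum_y|\sum_x\Delta_yf(x)|\gtrapprox1$, and $U_2(f)\gtrapprox1$ by Cauchy–Schwarz.

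Let $k\ge2$. In (8), shift $x$ by $\sum_{j<k}(t_j+t_j')$, and average over $t_j\in I(D)$ and $t'_j\in I(D')$. Inside $V_{D,h}$ substitute $v_j=y_j-t_j$, and do likewise in $V_{D',h'}$. Each $y_j$ takes $O(|I(D)|)$ values, and its weight $\mu_D(y_j-t_j)$ is at most $1/|I(D)|$. For fixed $y_j$ and $y_j'$, every weight and every factor in the two $V$'s omits one of the $2k-2$ variables $t_j,t'_j$.

So (5) applies. Using the bound on the law of $h-h'$, we obtain
$$N^{-2}\sum_y\mathbb E_{D,D'}[\Delta_yf]_{D^{(k-1)},\,D'^{(k-1)}}\gtrapprox1.$$
Let $g=\Delta_yf$ be one of the $\gtrapprox N^2$ functions for which this expectation is $\gtrapprox1$, and put $n=K_{k-1}$. The inductive hypothesis in $D$ gives
$$1\lessapprox\mathbb E_{D'}\mathbb E_{v\sim\mu_{D'}^{k-1}}U_n(\Delta_vg)=N^{-2n}\sum_{h\in(\mathbb Z^2)^n}\mathbb E_{D'}[\Delta_hg]_{D'^{(k-1)}}.$$
The inductive hypothesis in $D'$ now gives $U_{2n}(g)\gtrapprox1$. Summing over $y$ gives $U_{2n+1}(f)\gtrapprox1$. ∎

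### Degree lowering

Write $e_\xi(x)=e(\xi\cdot x)$.

**Lemma 14.** *Let $1\le l\le m$. Suppose $f_1,\dots,f_l$ are local, $f_i=e_{\xi_i}$ for $i>l$, and $|\Lambda_c(f_1,\dots,f_m)|\gtrapprox N^2$. Then every $\xi_i$ with $i>l$ is major, and $|\hat f_1(\xi)|\gtrapprox N^2$ for some major $\xi$.*

*Proof.* We induct on $l$. If $l=1$, put $\xi_1=-\sum_{i>1}\xi_i$. Then
$$\Lambda_c=\hat f_1(\xi_1)\,\mathbb E_{z,w}\,c(z)\,e\Big(\sum_i\xi_i\cdot wa_i(z)\Big),$$
and Lemma 12 applies.

Let $l\ge2$. Define the local function
$$F=\mathbb E_{z,w}F_{z,w},\qquad F_{z,w}(x)=c(z)\prod_{i\ne l}f_i\big(x+w(a_i(z)-a_l(z))\big).$$
Putting a function $g$ in the $l$th slot of $\Lambda_c$ gives $\sum_x g(x)F(x)$. Hence $\sum|F|^2\gtrapprox N^2$, and Lemma 13 with $\bar F$ in that slot gives $U_K(F)\gtrapprox1$. We claim that
$$U_{k+2}(F)\gtrapprox1\quad\Longrightarrow\quad U_{k+1}(F)\gtrapprox1\qquad(k\ge1).\tag{9}$$
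Given this, $U_2(F)\gtrapprox1$, so $F$ has a Fourier coefficient $\gtrapprox N^2$. We may then replace $f_l$ by a character, and the case $l-1$ finishes the proof.

To prove (9), let $J$ be a large constant multiple of $N$. For each $h\in(\mathbb Z^2)^k$, Plancherel modulo $J$ gives
$$U_2(\Delta_hF)\ll N^{-4}\max_{\xi\in J^{-1}\mathbb Z^2}|\widehat{\Delta_hF}(\xi)|^2.$$
So there are a set $H\subset\square(J)^k$ with $|H|\gtrapprox N^{2k}$, and frequencies $\theta(h)\in J^{-1}\mathbb Z^2/\mathbb Z^2$, such that
$$\Big|\sum_x\Delta_hF(x)\,e(\theta(h)\cdot x)\Big|\gtrapprox N^2\qquad(h\in H).\tag{10}$$
Put $\theta=0$ outside $H$.

Sum (10) over $H$, removing the absolute values with phases $u(h)$, where $|u|=1_H$. In $\Delta_hF(x)$, every factor except $\mathcal C^kF(x+h_1+\dots+h_k)$ omits some $h_j$. Expand that one factor as an average over $z,w$. For fixed $x,z,w$, apply the box inequality to
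$$G(h)=u(h)\,e(\theta(h)\cdot x)\,\mathcal C^kF_{z,w}(x+h_1+\dots+h_k).$$
Then use Hölder's inequality, extend the sum to all $x$ by positivity, and translate $x$. This yields
$$\sum_{\substack{h^0,h^1\\\text{all }h^\nu\in H}}\Big|\sum_xe(\partial\theta\cdot x)\,\mathbb E_{z,w}\Delta_{h^1-h^0}F_{z,w}(x)\Big|\gtrapprox N^{4k+2},$$
where $\partial\theta=\sum_\nu(-1)^{k+|\nu|}\theta(h^\nu)$.

Differencing turns characters into unimodular constants independent of $z,w$. So each summand equals
$$\big|\Lambda_{|c|^{2^k}}\big(\Delta_{h^1-h^0}f_1,\dots,\Delta_{h^1-h^0}f_{l-1},e_{\partial\theta},1,\dots,1\big)\big|.$$
By the case $l-1$, the frequency $\partial\theta$ is major for $\gtrapprox N^{4k}$ of the pairs.

The grid $J^{-1}\mathbb Z^2/\mathbb Z^2$ has only $\lessapprox1$ major points. Pigeonhole the values of $\partial\theta$ and $h^1$. We find that $\theta(h)=\sum_{j=1}^k\theta_j(h)$ for $\gtrapprox N^{2k}$ elements $h\in H$, where $\theta_j$ does not depend on $h_j$.

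Square (10) for these $h$, and extend the sum to all $h$ by positivity:
$$\sum_{x,y}\sum_h\Delta_h\Delta_yF(x)\prod_je(-\theta_j(h)\cdot y)\gtrapprox N^{2k+4}.$$
For fixed $x,y$, the box inequality in $h$ removes every factor except $\mathcal C^k\Delta_yF(x+h_1+\dots+h_k)$. Summing over $x$ and $y$ gives
$$N^{4k+4}\lessapprox\sum_{h^0,h^1\in\square(J)^k}\Big|\sum_x\Delta_{h^1-h^0}F(x)\Big|^2\ll N^{4k+4}\,U_{k+1}(F).$$
This proves (9). ∎

### Proof of Proposition 8

Put $\tau=L^{-A}$. By Lemma 12, for every $C$ the function
$$\xi\mapsto\mathbb E_z\big|\mathbb E_we\big(\xi\cdot w(a_1(z)-a_2(z))\big)\big|$$
is at most $L^{-C}$ outside a set of major frequencies. This set has measure $\lessapprox N^{-2}$, and it lies in $\mathfrak M$ if $B$ is large. Plancherel's theorem therefore proves the case $m=2$. For any $m$ and any finite set $E$ it also gives
$$\Lambda_1(1_E,1_E,1,\dots,1)\le L^{-C}|E|+L^{C'}|E|^2/N^2,\tag{11}$$
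where $C'$ depends on $C$.

Let $m\ge3$ and $r>m$. Replace each $g_i$ by $g_i'=g_i1_{\{h\le1/\tau\}}$. A product in $\Lambda_c$ changes only if the largest of its $m$ values of $h$ exceeds $1/\tau$. The product is then at most $\tau$ times the $r$th power of that value. So the total error is at most $m\tau\sum h^r$.

Take a partition of unity by translates $\psi$ of a nonnegative bump function that is smooth at scale $N$. For each $\psi$ choose a square $Y$ of side $O(N)$ that contains all the points $x+wa_i(z)$ whenever $x+wa_1(z)\in\operatorname{supp}\psi$. These squares have bounded overlap. With $\mathcal E=\sum_{Y}(h^2+h^r)$, it suffices to prove
$$|\Lambda_c(g_1'\psi,g_2'1_Y,\dots,g_m'1_Y)|\ll\tau\mathcal E.\tag{12}$$

*Large $\mathcal E$.* The left side is $O(\tau^{-m}N^2)$. So (12) holds if $\mathcal E\ge\tau^{-m-1}N^2$.

*Small $\mathcal E$.* Consider first the products in which some value of $h$ is at most $\tau^m$. Bounding $m-3$ other factors by $1/\tau$, each such product is at most $\tau\sum_ih(x+wa_i(z))^2$. They contribute $O(\tau\mathcal E)$.

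In the remaining products all points lie in $E=\{y\in Y:h(y)>\tau^m\}$, and $|E|\le\tau^{-2m}\mathcal E$. They contribute at most $\tau^{-m}$ times the right side of (11). Taking $C=(3m+1)A$, we obtain (12) whenever $\mathcal E\le L^{-C_1}N^2$, for some $C_1$ independent of $r$ and $B$.

*Intermediate $\mathcal E$.* Suppose $L^{-C_1}N^2<\mathcal E<\tau^{-m-1}N^2$ and the left side of (12) exceeds $\tau\mathcal E$. Multiply each function by $\tau$ and apply Lemma 14 with $l=m$. This gives a major $\xi$ with
$$|\widehat{g_1'\psi}(\xi)|\ge L^{-C_2}N^2.\tag{13}$$
All exponents here are independent of $r$ and $B$.

If $B$ is large, $\hat g_1$ vanishes within $1/(4R)$ of $\xi$. Since $N/R=N^{0.01}$, the function $\psi$ differs by $O(1/N)$ in $\ell^1$ from one whose Fourier transform is supported within $1/(4R)$ of 0. As $|g_1|\le N$, this gives $\widehat{g_1\psi}(\xi)=O(1)$. Also
$$\|(g_1-g_1')\psi\|_1\le\tau^{r-1}\mathcal E\le\tau^{r-m-2}N^2.$$
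For large $r$ these two bounds contradict (13). This proves Proposition 8, and completes the proof of Theorem 1. ∎

## 6. Applications

*Proof of Theorem 2.* Propositions 4 and 6 imply the following statement, on taking $q=Q!$ with $Q$ large.

> For every $\eta>0$ there is $q$ such that for every $\delta>0$ there is $\lambda_0$ with this property. If $g\in\ell^2(\mathbb Z^4)$ is real, $|g|\le1$, and $\hat g$ vanishes within $\delta$ of $q^{-1}\mathbb Z^4$, then
> $$\Big|\Big\{\sup_{\lambda\ge\lambda_0,\ 4\nmid\lambda}|A_\lambda g|>\eta\Big\}\Big|\le\eta\|g\|_2^2.\tag{14}$$

Assume $p<\infty$. By Calderón's transference principle [Ca], Theorem 1 holds on $L^p(X,\mu)$, with a constant independent of the action. So we may assume that $f$ is real and $|f|\le1$.

Fix $\eta$ and the corresponding $q$. For $n\geq3$ let $k_n$ be the kernel with $\hat k_n(\xi)=\sum_{b\in\mathbb Z^4}\phi_4(n(q\xi-b))$. It satisfies $\|k_n\|_1\le C$ for an absolute constant $C$. For $x\in X$ let $f_{x,J}(u)=f(T^ux)1_{[-J,J]^4}(u)$.

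Apply (14) to $(f_{x,J}-k_n*f_{x,J})/(1+C)$, with $\lambda$ restricted to a finite range. Integrate in $x$, divide by $(2J+1)^4$, let $J\to\infty$, and then remove the restriction. This gives
$$\mu\Big\{\limsup_\lambda|A_\lambda(f-k_n*f)|>(1+C)\eta\Big\}\le\eta.$$
By the spectral theorem, $k_n*f\to\mathbb E(f\mid\mathcal K_q)=0$ in $L^2$ as $n\to\infty$. These functions are uniformly bounded, so they also converge in $L^p$. The maximal inequality now gives
$$\mu\Big\{\limsup_\lambda|A_\lambda f|>(2+C)\eta\Big\}\le\eta.$$
Let $\eta\to0$. ∎

*Proof of Theorem 3.* Assume $\eta<\delta$. Let $X$ be the orbit closure of $1_E$ in $\{0,1\}^{\mathbb Z^4}$, and let $\Omega=\{x:x(0)=1\}$. By Furstenberg's correspondence principle, $X$ carries an invariant probability measure $\mu$ with $\mu(\Omega)=\delta$. Write $1_\Omega=f_1+f_2+f_3$, where
$$f_1=\mathbb E(1_\Omega\mid\mathcal K_q),\qquad f_3=1_\Omega-\mathbb E(1_\Omega\mid\mathcal K).$$
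By martingale convergence, a suitable $q$ makes $\|f_2\|_6$ as small as we like. Since $\{f_1\le\delta-\eta/3\}\in\mathcal K_q$, its intersection with $\Omega$ has measure at most $\delta-\eta/3$. Hence
$$\mu\big(\Omega\cap\{f_1>\delta-\eta/3\}\big)\ge\eta/3.$$

Now form the averages $A_\lambda$ for the action $u\mapsto T^{qu}$. This action has the same $\mathcal K$, and $A_\lambda f_1=f_1$. Use the maximal inequality to choose $q$, and then Theorem 2 to choose $\lambda_0$, so that
$$\sup_{\lambda\ge\lambda_0,\ 4\nmid\lambda}\big(|A_\lambda f_2|+|A_\lambda f_3|\big)\le2\eta/3$$
outside a set of measure less than $\eta/3$.

Some point of $\Omega$ therefore has $A_\lambda1_\Omega\ge\delta-\eta$ for all admissible $\lambda\ge\lambda_0$. Every finite pattern in that point occurs in a translate of $E$, which proves the theorem. ∎
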